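# Counting points on Cayley–Salmon hypersurfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Manin's conjecture over $\mathbf Q$, with Peyre's constant, for the hypersurfaces $L_1\cdots L_n=M_1\cdots M_n$, where the $L_i$ and $M_j$ are general linear forms in $s$ variables and $(2-\frac1{40})n\le s<2n$.

&nbsp;

The conjectures of Manin and Peyre [FMT, Pey] predict the number of rational points of bounded height on a Fano variety. For a hypersurface of degree $n$ in $s$ variables, the main general tool is the circle method. Birch's theorem [Bir] requires a singular locus of codimension exponential in $n$, and even square-root cancellation in the exponential sums only reaches $s>2n$. Results beyond this barrier depend on special structure. On the line $s=2n$ there are the cubic fourfold of Blomer, Brüdern and Salberger [BBS], its analogues of higher degree treated by Destagnol [Des], and the cubic fourfold of Browning, Munshi and Wang [BMW].

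This article concerns the equation
$$L_1\cdots L_n=M_1\cdots M_n,$$
where the $2n$ forms are linear in $s=2n-r$ variables. For $(n,r)=(3,2)$ it is the Cayley–Salmon equation of a cubic surface. For $r=0$ the hypersurface is toric, so the conjecture is known [BT, Sal]. That count also appears in the theory of random multiplicative functions [HNR, HL]. For $r=1$, the Segre cubic ($n=3$) was studied by Vaughan and Wooley [VW] and settled by de la Bretèche [dlB], and upper bounds for larger $n$ are given in [VW, BNR]. We know of no earlier asymptotic formula for general forms with $r\ge2$ and $n\ge3$.

We establish the conjecture for all $1\le r\le n/40$ (Theorem 2.1). The number of variables may therefore lie below the square-root barrier by a fixed proportion. For $r\ge 2$ these hypersurfaces depend on $r(2n-r)-2n+2$ parameters.

Following Salberger [Sal], we first lift the count to a torsor (Section 1). As in [VW], the values of the $L_i$ and $M_j$ become the row and column products of an $n\times n$ matrix of integers. We then apply the circle method to the $r$ linear relations between these products. A partition of the columns into two sets turns the exponential sum into a bilinear form whose kernel is a tensor product over the rows. Each row then gives a saving of Vinogradov's type, unless a single entry dominates it. When many rows are dominated, we use instead the fact that the equations are linear in the dominant entries. Exploiting linearity in part of the torsor coordinates is a familiar device (see for example [Bou, BBS]). Proposition 3.5 combines the two mechanisms without any logarithmic loss.

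The constant $1/40$ has not been optimised. The method gives nothing for cubic surfaces, and we do not obtain an explicit error term.

## 1. Lifting the count to a torsor

### 1.1. The hypersurfaces

**Notation 1.1.** Throughout,
$$r\ge1,\qquad n\ge40r,\qquad s=2n-r,\qquad k=(n-1)^2.$$
We fix linear forms $L_1,\dots,L_n,M_1,\dots,M_n\in\mathbf Z[t_1,\dots,t_s]$ such that

**(H)** any $s$ of the $2n$ forms are linearly independent.

Put $\Phi=\prod L_i-\prod M_j$. Let $X\subset\mathbf P^{s-1}$ be the hypersurface $\Phi=0$, and $V$ its affine cone. The map $t\mapsto(x,y)=(L(t),M(t))$ identifies $\mathbf Q^s$ with a subspace
$$F(x,y):=\sum_i x_ia_i-\sum_j y_jb_j=0,\qquad a_i,b_j\in\mathbf Z^r.$$
Condition (H) says that any $r$ of the $2n$ vectors $a_i,b_j$ are independent. A *minor* is a polynomial
$$\det\big(x_{i_1}a_{i_1}-y_{j_1}b_{j_1},\ \dots,\ x_{i_r}a_{i_r}-y_{j_r}b_{j_r}\big)$$
with $i_1,\dots,i_r$ distinct and $j_1,\dots,j_r$ distinct. Let $X^\circ\subset X$ be the open set where all $x_i,y_j$ are nonzero. Let $X_0\subset X^\circ$ be the open set where, in addition, no minor vanishes.

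**Proposition 1.2.**

1. $X$ is normal, geometrically integral and $\mathbf Q$-rational, and $X_0\neq\varnothing$.
2. The geometric class group of $X$ is generated by the divisors $\Pi_{ij}=\{x_i=y_j=0\}$. Its dual is the lattice of integer matrices whose row and column sums are all equal, which has rank $k+1$. The dual of the effective cone consists of the real matrices of this kind with nonnegative entries.
3. If $X^\circ$ is smooth, then $X$ has a small projective resolution $\widetilde X$.

*Proof.* By (H), near a point outside $X^\circ$ the variety $X$ is étale locally the product of an affine space and a hypersurface $u_1\cdots u_a=v_1\cdots v_b$. This model is regular in codimension 2, and is smooth off the coordinate hyperplanes. So the singular locus of the affine variety $X^\circ$ is closed in $X$, hence finite. It follows that $X$ is normal and geometrically integral. By (H), a minor is a nonzero form of degree $r<n$ in $t$, so $X_0\neq\varnothing$.

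Put $\xi_i=x_i/y_i$. Then $X^\circ$ is given by
$$\prod\xi_i=1,\qquad \sum_i y_i(\xi_ia_i-b_i)=0,\qquad \prod y_i\ne0. \tag{1.1}$$
In the torus $\prod\xi_i=1$, let $T'$ be the open set where any $n-2$ of the vectors $\xi_ia_i-b_i$ have rank $r$. A nonzero linear form that kills $n-2$ of them determines all but at most $r+1$ of the $\xi_i$. So the complement of $T'$ has dimension at most $2r$. It has codimension at least 2 in the torus, and its preimage has codimension at least 2 in $X^\circ$.

Over $T'$, the linear equations in (1.1) define a $\mathbf P^{n-r-1}$-bundle, and the equations $y_i=0$ cut out $n$ distinct hyperplanes in each fibre. Thus $X$ is rational, the class group of $X^\circ$ is trivial, and the units of $X^\circ$ are generated by the constants and the $x_i/y_j$. Since $x_i$ has divisor $\sum_j\Pi_{ij}$ and $y_j$ has divisor $\sum_i\Pi_{ij}$, the description of the class group follows.

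General lines in the fibres lie in the smooth locus and sweep out a dense subset of $X$. Their class is the identity matrix. Permuting the $y_j$ gives covering families whose classes are all the permutation matrices. By Birkhoff's theorem, these generate the cone of nonnegative matrices with equal line sums. This proves (2).

The cone $\prod x_i=\prod y_j$ is the affine toric variety attached to the cone over a product of two simplices. The staircase triangulation is regular and unimodular [DRS, §6.2], so it gives a small projective toric resolution of the corresponding hypersurface in $\mathbf P^{2n-1}$. The subspace $F=0$ is transversal to the open orbit because $X^\circ$ is smooth, and to the other orbits by (H). Its preimage is the required $\widetilde X$. ∎

*Remark 1.3.* By generic smoothness of the function $\prod L_i/\prod M_j$, replacing $L_1$ by $cL_1$ makes $X^\circ$ smooth for all but finitely many $c$.

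### 1.2. Parametrisation

For an $n\times n$ matrix $z$, put
$$x_i(z)=\prod_jz_{ij},\qquad y_j(z)=\prod_iz_{ij},\qquad \pi(z)=(x(z),y(z)),$$
and write $F(z)=F(\pi(z))$. A matrix of positive integers is *reduced* if $\gcd(z_{ij},z_{i'j'})=1$ whenever $i<i'$ and $j>j'$. Let $\chi_p$ be the indicator function on $\mathbf Z_p^{n^2}$ of this condition at the prime $p$. The next lemma is the factorisation of [VW, §8], normalised so as to be unique.

**Lemma 1.4.** *The map $\pi$ is a bijection from the reduced matrices onto the solutions of $\prod x_i=\prod y_j$ in positive integers.*

*Proof.* We work one prime at a time. If $v_p(z_{11})$ were smaller than both $v_p(x_1)$ and $v_p(y_1)$, then $p$ would divide some $z_{1j}$ and some $z_{i1}$ with $i,j>1$. So $v_p(z_{11})=\min(v_p(x_1),v_p(y_1))$. This exhausts the first row or the first column. Delete that line and continue by induction. The procedure is forced, and it produces a reduced matrix. ∎

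### 1.3. Local densities

For a place $v$, let $\omega_v$ be the measure on the smooth locus of $V(\mathbf Q_v)$ attached to the Leray form
$$\frac{dx\,dy}{d(\prod x_i-\prod y_j)\wedge dF}.$$
This form is a rational multiple of $dt/d\Phi$. By the product formula, either form may be used in (1.2) below. Put
$$\sigma_v=\omega_v\{t\in V(\mathbf Q_v):\max_l|t_l|_v\le1\}.$$
Let $\lambda_v$ be the Leray measure $dz/dF$ on the set of $z\in(\mathbf Q_v^\times)^{n^2}$ at which $F(z)=0$ and $dF$ has rank $r$.

**Lemma 1.5.** *For $g$ locally constant on $\mathbf Z_p^{2n}$,*
$$\int_{\mathbf Z_p^{n^2}}\chi_p\,(g\circ\pi)\,d\lambda_p=\Big(1-\frac1p\Big)^k\int_{\mathbf Z_p^{2n}} g\,d\omega_p .$$
*For $f\in C_c(\mathbf R_{>0}^{2n})$ and $\rho\in C_c(\mathbf R)$ with $\int\rho=1$,*
$$\int_{\mathbf R_{>0}^{n^2}} f(\pi(z))\prod_{i,j<n}\rho(\log z_{ij})\,d\lambda_\infty=\int f\,d\omega_\infty .$$

*Proof.* The $k$ entries $z_{ij}$ with $i,j<n$, together with $x_1,\dots,x_n,y_1,\dots,y_{n-1}$, form a basis of characters of $\mathbf G_m^{n^2}$. Both $dz$ and $dx\,dy/d(\prod x_i-\prod y_j)$ equal $\prod x_i$ times the standard invariant form of the relevant torus. This gives the real formula.

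At $p$, the proof of Lemma 1.4 matches the valuation matrices allowed by $\chi_p$ bijectively with the valuation vectors of $(x,y)$. The unit groups of the two tori have volumes $(1-1/p)^{n^2}$ and $(1-1/p)^{2n-1}$, whose ratio is $(1-1/p)^k$. ∎

### 1.4. The conjecture of Manin and Peyre

For an open set $U\subset X$, let $N_U(B)$ be the number of points of $U(\mathbf Q)$ whose primitive representatives $t\in\mathbf Z^s$ satisfy $\max|t_l|\le B$. Let $\mathcal B$ be the polytope of doubly stochastic $n\times n$ matrices, with volume measured in the coordinates indexed by $i,j<n$. Put
$$c(X)=\frac{\operatorname{vol}(\mathcal B)}{2\,\zeta(n-r)}\;\sigma_\infty\prod_p\Big(1-\frac1p\Big)^k\sigma_p. \tag{1.2}$$

**Question 1.6.** Is $N_U(B)\sim c(X)\,B^{n-r}(\log B)^k$ for all sufficiently small $U\ne\varnothing$?

When $X^\circ$ is smooth, this is the conjecture of Manin and Peyre for $\widetilde X$. Indeed, $-K_{\widetilde X}$ is the pullback of $\mathcal O(n-r)$. By Proposition 1.2 the Picard group is split of rank $k+1$, so $\beta(\widetilde X)=1$ and
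$$\alpha(\widetilde X)=\frac1{k!}\int_0^\infty e^{-(n-r)u}\operatorname{vol}(\mathcal B)\,u^k\,du=\frac{\operatorname{vol}(\mathcal B)}{(n-r)^{k+1}}.$$
The resolution is crepant. Integrating along the fibres of $V\setminus\{0\}\to X$, as in [Pey, §5], gives the local Tamagawa volumes
$$\frac{n-r}2\,\sigma_\infty\qquad\text{and}\qquad\frac{1-p^{-(n-r)}}{1-p^{-1}}\,\sigma_p .$$
The convergence factors are $(1-1/p)^{k+1}$. Peyre's prediction at anticanonical height $B^{n-r}$ is therefore the formula of Question 1.6.

## 2. The case of codimension at most $n/40$

### 2.1. Statement

**Theorem 2.1.** *Let $1\le r\le n/40$, and let $L_1,\dots,M_n$ be integral linear forms in $2n-r$ variables satisfying (H). Then the product in (1.2) converges absolutely, and $0<c(X)<\infty$. For every nonempty open set $U\subset X_0$,*
$$N_U(B)\sim c(X)\,B^{n-r}(\log B)^{(n-1)^2}\qquad(B\to\infty).$$

**Corollary 2.2.** *If moreover $X^\circ$ is smooth, the conjecture of Manin and Peyre holds for $\widetilde X$ with this height.*

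*Remark 2.3.* In general $X_0$ cannot be replaced by $X^\circ$. Suppose that some $\alpha\in\mathbf Q^r$ satisfies $\prod\alpha\cdot a_i=\prod\alpha\cdot b_i\neq0$. Then the fibre of (1.1) over $\xi_i=\alpha\cdot b_i/\alpha\cdot a_i$ is a projective linear space of dimension at least $n-r$. It carries $\gg B^{n-r+1}$ points.

### 2.2. First reductions

We say that $(x,y)$ *lies over* $U$ if it belongs to the cone over $U$, and that $z$ lies over $U$ if $\pi(z)$ does. Let $f\in C_c(\mathbf R^{2n})$. Let $g=\prod g_p$, where $g_p$ is locally constant on $\mathbf Z_p^{2n}$ and equals 1 for almost all $p$. Put
$$N(B;f,g)=\sum_{(x,y)\in\mathbf Z^{2n}\text{ over }U}f\Big(\frac{(x,y)}B\Big)\,g(x,y).$$
We shall prove that
$$\frac{N(B;f,g)}{B^{n-r}(\log B)^k}\longrightarrow\operatorname{vol}(\mathcal B)\int f\,d\omega_\infty\prod_p\Big(1-\frac1p\Big)^k\int g_p\,d\omega_p, \tag{2.1}$$
where all the integrals are finite and the product converges absolutely.

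This implies the theorem. The condition $t\in\mathbf Z^s$ is a congruence condition on the integral solutions of $F=0$, so it is detected by a suitable $g$. The condition $\max|t_l|\le B$ can be approximated from both sides by continuous functions, since $\omega_\infty$ is homogeneous of degree $n-r$. Möbius inversion and the choice of sign give the factor $1/(2\zeta(n-r))$. Each $\sigma_v$ is positive because $X$ has smooth rational points.

**Notation 2.4.** Fix $K\ge2$. A *box* is a real matrix $D=(D_{ij})$ with all $D_{ij}\ge1$. An integer matrix $z$ *belongs to* $D$ if $D_{ij}/K\le z_{ij}\le KD_{ij}$ for all $i,j$. The symbols $\mathbf E$ and $\mathbf P$ refer to a uniformly random such matrix, whose entries are independent. Put
$$A_i=\prod_jD_{ij},\qquad A'_j=\prod_iD_{ij},\qquad C_i=A_i/\max_jD_{ij}.$$
Thus $C_i$ is small when one entry dominates row $i$. We write $e(u)=\exp(2\pi iu)$, and $\|u\|$ for the distance from $u$ to $\mathbf Z$. Implied constants may depend on $n$, $K$, $\varepsilon$ and the forms.

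After lifting by Lemma 1.4, the sum $N(B;f,g)$ splits into boxes of three kinds. Boxes with a row or column product much smaller than $B$ are controlled by Proposition 4.2. Boxes with a small entry are few, and each is bounded by Lemma 4.1. The remaining boxes give the main term, and are evaluated in Proposition 4.3. All three statements rest on Proposition 3.5.

## 3. Auxiliary lemmas

### 3.1. Splitting the columns

For a partition $J\sqcup J'$ of the columns, put $P_i=\prod_{j\in J}D_{ij}$ and $P_i'=\prod_{j\in J'}D_{ij}$.

**Lemma 3.1.** *Let $Z\ge1$, and let $R_1$ be a set of rows with $C_i\ge Z$. Given any family of disjoint pairs of columns, there is a partition that separates each pair and satisfies*
$$\prod_{i\in R_1}\min(P_i,P_i',G)\ge G^{|R_1|/4}\qquad\text{for all }1\le G\le Z.$$

*Proof.* We may assume $Z>1$. Orient each pair at random, and assign each other column at random, all choices being independent. Any two columns are then separated with probability at least $1/2$.

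Fix $i\in R_1$. Put $l_j=\log D_{ij}$ and $l=\sum_j l_j$. Then
$$\mathbf E(\log P_i\,\log P_i')\ge\frac12\sum_{j<j'}l_jl_{j'}=\frac14\Big(l^2-\sum_j l_j^2\Big)\ge\frac l4\log C_i .$$
Write $\min(P_i,P_i')=C_i^{\kappa_i}$. One of the two sides omits the largest entry, so $0\le\kappa_i\le1$. Since $\log P_i\log P'_i\le l\kappa_i\log C_i$, we get $\mathbf E\kappa_i\ge1/4$. Choose a partition with $\sum_{i\in R_1}\kappa_i\ge|R_1|/4$, and use $\min(P_i,P_i',G)\ge G^{\kappa_i}$. ∎

### 3.2. An estimate for one row

In this subsection $z_1,\dots,z_n$ are the entries of one row, with sizes $D_1,\dots,D_n$.

**Lemma 3.2.** *Let $u=\prod_{j\in J}z_j$ and $P=\prod_{j\in J}D_j$. Let $q\ge1$ be an integer and $0<\eta\le1$.*

1. *$\mathbf P(u=m)\ll P^{-1+\varepsilon}$ for every $m$.*
2. *$\mathbf E\gcd(q,u)\ll q^\varepsilon$.*
3. *The probability that $u$ lies in a given class modulo $q$ and in a given interval of length $\eta P$ is $\ll(\eta/q+1/P)^{1-\varepsilon}$.*

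*Proof.* Part (1) is the divisor bound. For (2), use $\gcd(q,u)\le\prod_j\gcd(q,z_j)$ and $\mathbf P(h\mid z_j)\ll1/h$.

For (3), suppose first that $D_j\ge q/\eta$ for some $j\in J$. Fix the other variables and put $h=\gcd(q,u/z_j)$. Then $z_j$ is confined to one class modulo $q/h$ and to an interval of length $O(\eta D_j)$. This has probability $\ll\eta h/q$, and (2) applies. Otherwise $P\le(q/\eta)^n$, and we apply (1), with $\varepsilon/n$ in place of $\varepsilon$, to each of the at most $\eta P/q+1$ possible values. ∎

For $\theta\in\mathbf R/\mathbf Z$ and $Q\ge1$, put
$$\Gamma(\theta,Q)=\min_{q\ge1}\big(q+Q\|q\theta\|\big).$$
This is nondecreasing in $Q$. The next lemma is Vinogradov's bilinear estimate without the usual factor $Q^\varepsilon$. Removing that factor matters because the minimum below may be bounded.

**Lemma 3.3.** *Let $J\sqcup J'=\{1,\dots,n\}$. Let $u,u'$ be the two corresponding products, of sizes $P,P'$, and put $Q=PP'$. For any functions $\phi$ of $(z_j)_{j\in J}$ and $\phi'$ of $(z_j)_{j\in J'}$,*
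$$\big|\mathbf E\,\phi\,\phi'\,e(\theta uu')\big|^2\ll\min\big(\Gamma(\theta,Q),P,P'\big)^{-1+\varepsilon}\ \mathbf E|\phi|^2\ \mathbf E|\phi'|^2 .$$

*Proof.* Normalise so that $\mathbf E|\phi|^2=\mathbf E|\phi'|^2=1$, and call the left side $\Sigma$. Put $\Gamma=\Gamma(\theta,Q)$ and $\delta=1/(4n)$. We may assume that $Q$ is large.

Dirichlet's theorem gives coprime $a,q$ with $q\le2Q/\Gamma$ and $|q\theta-a|\le\Gamma/(2Q)$. The definition of $\Gamma$ forces $q\ge\Gamma/2$. By [Vau, Lemma 2.2], if $|\theta-a/q|\le q^{-2}$ and $M,T\ge1$, then
$$\sum_{1\le h\le M}\min(T,\|h\theta\|^{-1})\ll(MT/q+M+q)\log(2Mq).$$
Hence, for $1\le T\le Q$,
$$\sum_{0<|h|\ll Q/T}\min(T,\|h\theta\|^{-1})\ll Q^{1+\varepsilon}\big(\Gamma^{-1}+T^{-1}\big). \tag{3.1}$$

*Case 1: $\Gamma,P,P'\ge Q^\delta$.* Collect terms according to the values of $u$ and $u'$. By Lemma 3.2(1), the two resulting sequences have squared $\ell^2$ norms $\ll P^{-1+\varepsilon}$ and $\ll P'^{-1+\varepsilon}$. The Cauchy–Schwarz inequality and (3.1) give
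$$\Sigma\ll Q^{-1+\varepsilon}\sum_{|h|\ll P}\min(P',\|h\theta\|^{-1})\ll Q^{2\varepsilon}\big(P^{-1}+P'^{-1}+\Gamma^{-1}\big).$$
This suffices.

In the other cases, let $T=D_{j_0}\ge Q^{1/n}$ be the largest size. By symmetry we may assume $j_0\in J'$, and we write $u'=z_{j_0}u''$. Apply the Cauchy–Schwarz inequality in the variables of $J'$ and expand the square. Using $2|\phi_1\phi_2|\le|\phi_1|^2+|\phi_2|^2$ and summing the geometric series in $z_{j_0}$, we obtain
$$\Sigma\ll\max_{m\asymp P}\ \mathbf E\min\Big(1,\frac1{T\|h\theta\|}\Big),\qquad h=(u-m)u''. \tag{3.2}$$
Here $|h|\ll Q/T$.

*Case 2: $\Gamma\ge Q^\delta>\min(P,P')$.* Since $P'\ge T$, we have $P<Q^\delta$. The event $h=0$ has probability $\ll P^{-1+\varepsilon}$. Each nonzero value of $h$ has probability $\ll Q^{-1+\varepsilon}T$, by the divisor bound and Lemma 3.2(1). So (3.1) gives $\Sigma\ll P^{-1+\varepsilon}+Q^{-\delta+2\varepsilon}$, which suffices.

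*Case 3: $\Gamma<Q^\delta$.* Now let $q$ attain the minimum defining $\Gamma$. Then $\theta=a/q+\beta$ with $\gcd(a,q)=1$, and $\Gamma=qY$ with $Y=1+Q|\beta|$. We have $|\beta h|\ll\Gamma/(qT)$, so $|\beta h|<1/(2q)$. The terms of (3.2) with $q\nmid h$ therefore contribute $\ll q/T\le1/\Gamma$.

If $q\mid h$, then $u\equiv m$ modulo $q'=q/\gcd(q,u'')$, and the minimum in (3.2) is $\ll(1+Y|u-m|/P)^{-1}$. Fix $u''$. By Lemma 3.2(3), these terms contribute
$$\ll\sum_{\substack{\eta=2^{-l}\\ 1/(2Y)\le\eta\le1}}\frac1{\eta Y}\Big(\frac\eta{q'}+\frac1P\Big)^{1-\varepsilon}\ll(q'Y)^{-1+\varepsilon}+P^{-1+\varepsilon}.$$
Averaging over $u''$ with Lemma 3.2(2) gives $\Sigma\ll\Gamma^{-1+2\varepsilon}+P^{-1+\varepsilon}$. ∎

### 3.3. Exponential sums on the torsor

**Notation 3.4.** Put $\nu=3r+\frac1{10}$. For $\alpha\in(\mathbf R/\mathbf Z)^r$ and $H\ge1$, let $\Gamma_H(\alpha)$ be the $r$-th smallest of the $n$ numbers $\Gamma(\alpha\cdot a_i,H)$.

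The set of $\theta$ with $\Gamma(\theta,H)\le G$ has measure at most $2G^2/H$. For any $r$ indices $i$, the map $\alpha\mapsto(\alpha\cdot a_i)_i$ preserves Haar measure, by (H). Hence
$$\operatorname{meas}\{\alpha:\Gamma_H(\alpha)\le G\}\ll G^{2r}H^{-r}. \tag{3.3}$$

**Proposition 3.5.** *Let $B\ge1$ and $H\ge B^{3/4}$. Let $D$ be a box with $A'_j\le B$ for all $j$, and let $R$ be a set of at least $31r$ rows with $A_i\ge H$. There exist a number $Z\ge\min(H^{1/3},\min_iC_i)$ and a polynomial $\Delta$, equal to $1$ or to a product of two minors, which depend only on $D,H,R$ and have the following property.*

*Fix the entries outside the rows of $R$. Let $w(z)=\prod w_{ij}(z_{ij})$ with $|w_{ij}|\le1$, and put*
$$S(\alpha)=\mathbf E\big[w(z)\,\mathbf 1_{\Delta\neq0}\;e(\alpha\cdot F(z))\big].$$
*Then, uniformly for $1\le G\le Z$,*
$$|S(\alpha)|\ll G^{-\nu}\quad\text{if }\Gamma_H(\alpha)\ge G, \tag{3.4}$$
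$$\int_{\Gamma_H(\alpha)\ge G}|S(\alpha)|\,d\alpha\ll H^{-r}G^{-1/10}. \tag{3.5}$$

*Proof.* Let $R_0$ consist of $2r$ rows of $R$ with the smallest values of $C_i$. Put $R_1=R\setminus R_0$ and
$$Z=\min\Big(H^{1/3},\ \max_{i\in R_0}C_i\Big).$$
Then $|R_1|\ge29r$, and $C_i\ge Z$ for $i\in R_1$.

If $Z=H^{1/3}$, put $\Delta=1$ and $I=I'=\varnothing$, and take the partition $J\sqcup J'$ given by Lemma 3.1 with no pairs.

If $Z<H^{1/3}$, let $j(i)$ be the column of the largest $D_{ij}$ in the row $i\in R_0$. Then
$$D_{i,j(i)}\ge H/Z>H^{2/3}\ge B^{1/2}.$$
Since the column products are at most $B$, these $2r$ columns are distinct. Group them into $r$ pairs and apply Lemma 3.1. This splits $R_0$ into sets $I,I'$ of size $r$, with $j(I)\subset J$ and $j(I')\subset J'$. Let $\Delta_I$ and $\Delta_{I'}$ be the minors attached to the positions $(i,j(i))$ for $i\in I$ and $i\in I'$ respectively, and put $\Delta=\Delta_I\Delta_{I'}$.

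In both cases, fix also all entries in the rows of $R_0$, except the $\tau_i=z_{i,j(i)}$ with $i\in I\cup I'$. It suffices to prove the bounds uniformly in the fixed entries. Let $\zeta$ and $\zeta'$ denote the blocks of entries indexed by $R_1\times J$ and $R_1\times J'$. For $i\in R_1$, write $x_i=u_iu_i'$ accordingly. Up to a constant vector,
$$F(z)=\sum_{i\in R_1}u_iu_i'\,a_i+\Big(\sum_{i\in I}x_ia_i-\sum_{j\in J}y_jb_j\Big)+\Big(\sum_{i\in I'}x_ia_i-\sum_{j\in J'}y_jb_j\Big).$$
The first bracket and $\Delta_I$ depend only on $\zeta$ and $(\tau_i)_{i\in I}$. The second bracket and $\Delta_{I'}$ depend only on $\zeta'$ and $(\tau_i)_{i\in I'}$. Averaging first over the $\tau_i$, we get
$$S(\alpha)=\mathbf E\Big[\phi_\alpha(\zeta)\,\phi'_\alpha(\zeta')\prod_{i\in R_1}e\big((\alpha\cdot a_i)\,u_iu_i'\big)\Big],\qquad|\phi_\alpha|,|\phi'_\alpha|\le1 .$$

The kernel is a tensor product over the rows of $R_1$. Its operator norm is therefore the product of the norms estimated in Lemma 3.3. Suppose that $\Gamma_H(\alpha)\ge G$ with $G\le Z$. Then $\Gamma(\alpha\cdot a_i,A_i)\ge G$ for all but at most $r-1$ of the rows $i\in R_1$. Lemma 3.1 gives
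$$|S(\alpha)|\ll\big(G^{29r/4-r}\big)^{-1/2+\varepsilon}\|\phi_\alpha\|_2\|\phi'_\alpha\|_2\ll G^{-\nu}\,\|\phi_\alpha\|_2\|\phi'_\alpha\|_2, \tag{3.6}$$
since $25r/8>\nu$. This proves (3.4).

Next we claim that
$$\int\|\phi_\alpha\|_2\,\|\phi'_\alpha\|_2\,d\alpha\ll Z^{3r}H^{-r}. \tag{3.7}$$
If $Z=H^{1/3}$, the right side equals 1 and there is nothing to prove. Otherwise fix $\zeta$. The $\tau_i$ lie in distinct rows and columns, so the first bracket has the form $c_0+\sum_{i\in I}\tau_ic_i$ with $c_0,c_i\in\mathbf Z^r$. Moreover $\Delta_I=\det(c_i)_{i\in I}\prod_{i\in I}\tau_i$.

If this determinant vanishes, then $\phi_\alpha(\zeta)=0$. If it does not, the bracket is an injective function of $(\tau_i)_{i\in I}$, and Parseval's identity gives
$$\int|\phi_\alpha(\zeta)|^2d\alpha\ll\prod_{i\in I}D_{i,j(i)}^{-1}\le(Z/H)^r.$$
The same holds for $\phi'_\alpha$. The Cauchy–Schwarz inequality now yields (3.7).

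By (3.6) and (3.7), the set $\Gamma_H(\alpha)\ge Z$ contributes $\ll H^{-r}Z^{-1/10}$ to (3.5). By (3.3) and (3.4), a range $G'\le\Gamma_H(\alpha)<2G'$ with $G\le G'\le Z$ contributes $\ll H^{-r}G'^{\,2r-\nu}$. Summing over dyadic $G'$ proves (3.5). ∎

## 4. Proof of the theorem

### 4.1. The boundary terms

**Lemma 4.1.** *Let $D$ be a box whose row and column products are at most $B$, and put $\Xi=B^n/\prod D_{ij}$. The number of $z$ belonging to $D$ and lying over $X_0$ is*
$$\ll B^{n-r}\,\Xi^{-1/2}.$$
*The number of these with $\chi_p(z)=0$ is $\ll p^{-2}B^{n-r}\Xi^{-1/2}$, uniformly in $p$.*

*Proof.* There are $O(B^n/\Xi)$ matrices belonging to $D$. If $\chi_p(z)=0$, then $p$ divides two entries in different rows. For given positions, this has probability $O(p^{-2})$. Both assertions follow at once if $\Xi\ge B^{2r}$.

Otherwise put $H=B\,\Xi^{-1/(8r)}\ge B^{3/4}$. Since $\prod_i(B/A_i)=\Xi$, fewer than $8r$ rows have $A_i<H$. Remove these rows and any two prescribed rows. At least $n-8r-1\ge31r$ rows remain, and we take them as $R$.

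The polynomial $\Delta$ does not vanish over $X_0$. By (3.5) with $G=1$, the probability that $z$ lies over $X_0$, conditionally on the removed rows, is therefore
$$\ll H^{-r}=B^{-r}\Xi^{1/8}.$$
This gives both assertions. ∎

**Proposition 4.2.** *Let $B\ge2$ and $0<\eta\le1$. The number of $(x,y)\in\mathbf Z^{2n}$ over $X_0$, with all coordinates at most $B$ in absolute value and at least one of them at most $\eta B$, is*
$$\ll\eta^{1/3}B^{n-r}(\log B)^k.$$

*Proof.* Absorb the signs into the $a_i$ and $b_j$, and lift by Lemma 1.4. Take $D_{ij}$ to be the largest power of 2 not exceeding $z_{ij}$. Then $\Xi\ge1/\eta$.

If $2^l\le\Xi<2^{l+1}$, every row and column product of $D$ lies in $(2^{-l-1}B,B]$. A box is determined by these products and by its $k$ entries with $i,j<n$. So there are $\ll(l+1)^{2n}(\log B)^k$ such boxes. Apply Lemma 4.1 and sum over $l$. ∎

### 4.2. An interior box

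**Proposition 4.3.** *Let $W_\infty\in C_c(\mathbf R_{>0}^{n^2})$. Let $W_p$ be locally constant on $\mathbf Z_p^{n^2}$, and equal to $1$ for almost all $p$. Let $B$ and $D$ vary so that all row and column products of $D$ equal $B$, and $\min D_{ij}\to\infty$. Then*
$$B^{r-n}\sum_{\substack{z\text{ reduced}\\ z\text{ over }U}}W_\infty(z/D)\prod_pW_p(z)\longrightarrow\int W_\infty\,d\lambda_\infty\prod_p\int\chi_pW_p\,d\lambda_p,$$
*where $z/D=(z_{ij}/D_{ij})$. The product converges absolutely.*

*Proof.* Write $W=W_\infty\prod_p W_p$, a function on $(\mathbf R_{>0}\times\widehat{\mathbf Z})^{n^2}$.

*Step 1: the circle method.* Suppose first that $W=\prod W_{ij}$. Here each $W_{ij}$ is the product of a continuous function with values in $[0,1]$, supported in $[1/K,K]$, and the indicator function of a residue class.

Let $E$ be any set of at most $r+1$ rows. Apply Proposition 3.5 with $H=B$ and with $R$ the complement of $E$. Note that $Z\to\infty$. Put
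$$\mathcal S(\alpha)=B^{-n}\sum_{z:\ \Delta\neq0}W(z/D,z)\,e(\alpha\cdot F(z)).$$
The polynomial $\Delta$ is one of finitely many nonzero polynomials in $z$, so the proportion of its zeros in the box tends to 0. Also $F(z)=B\,F(z/D)$. For $\gamma\in(\mathbf Q/\mathbf Z)^r$ and $\beta\in\mathbf R^r$, Riemann sums therefore give
$$\mathcal S(\gamma+\beta/B)\longrightarrow\widehat W(\gamma,\beta)=\widehat W_\infty(\beta)\prod_p\widehat W_p(\gamma_p),$$
locally uniformly in $\beta$. Here $\gamma_p$ is the $p$-primary part of $\gamma$, and $\widehat W_v$ is the Fourier transform of the image of $W_v\,dz$ under $F$.

At the same time, $\Gamma_B(\gamma+\beta/B)$ tends to the $r$-th smallest of the numbers $\operatorname{ord}(\gamma\cdot a_i)\,(1+|\beta\cdot a_i|)$. Call this limit $\Gamma^*(\gamma,\beta)$. Averaging (3.4) over the rows of $E$ and passing to the limit gives
$$|\widehat W(\gamma,\beta)|\ll\Gamma^*(\gamma,\beta)^{-\nu}\prod_{i\in E}\prod_j\int W_{ij}. \tag{4.1}$$
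By (H), we have $\Gamma^*(0,\beta)\asymp1+|\beta|$, and there are $O(G^{2r})$ elements $\gamma$ with $\Gamma^*(\gamma,0)\le G$. So $\widehat W_\infty$ is integrable and $\prod_p\widehat W_p(\gamma_p)$ is summable.

For fixed $G$, every $\alpha$ with $\Gamma_B(\alpha)<G$ has the form $\gamma+\beta/B$, with $(\gamma,\beta)$ in a compact set depending only on $G$. Apply (3.5), pass to the limit, and then let $G\to\infty$. We obtain
$$B^{r-n}\sum_{F(z)=0,\ \Delta\ne0}W(z/D,z)=B^r\int \mathcal S(\alpha)\,d\alpha\longrightarrow\prod_v\mu_v(W_v), \tag{4.2}$$
where $\mu_\infty(W_\infty)=\int\widehat W_\infty(\beta)\,d\beta$ and $\mu_p(W_p)=\sum_{\gamma_p}\widehat W_p(\gamma_p)$. The product converges absolutely.

*Step 2: the local factors.* By Fourier inversion,
$$\mu_v(W_v)=\lim\ \operatorname{vol}(O)^{-1}\int_{F(z)\in O}W_v\,dz,$$
where the ball $O\subset\mathbf Q_v^r$ shrinks to 0. Thus $\mu_v$ extends to a positive Radon measure. It agrees with $\lambda_v$ on the open set where all entries are nonzero and $dF$ has rank $r$. We show that the complement of this set is $\mu_v$-null.

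By (4.1), on compact sets the projection of $\mu_v$ to any $r+1$ rows has bounded density, with a bound independent of $v$. In particular, the sets $z_{ij}=0$ are null.

Now suppose that all entries are nonzero and that some $\alpha\neq0$ annihilates the image of $dF$. Then $(\alpha\cdot a_i)x_i=(\alpha\cdot b_j)y_j$ for all $i,j$, and the common value is nonzero by (H). Fix a nontrivial relation $\sum_{i\le r+1}\ell_ia_i=0$. It follows that $\sum_{i\le r+1}\ell_i/x_i=0$, which is a condition of measure zero on the first $r+1$ rows. Hence $\mu_v=\lambda_v$.

The same density bound, applied to two rows, gives
$$\int(1-\chi_p)\,d\lambda_p\ll p^{-2}. \tag{4.3}$$

*Step 3: the open set and the sieve.* By positivity and the Stone–Weierstrass theorem, (4.2) extends to every $W$ in the statement.

The solutions counted in (4.2) include all those lying over $U$. For any other solution, $z/D$ lies in the closed set of real matrices over $X\setminus U$. This set is $\lambda_\infty$-null because $X$ is irreducible. So (4.2) remains true when the sum is restricted to matrices over $U$.

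Apply this with $W_p$ replaced by $\chi_pW_p$ for $p\le p_0$. By Lemma 4.1, the matrices with $\chi_p(z)=0$ for some $p>p_0$ contribute $O_W(1/p_0)$ to the normalised sum. Let $p_0\to\infty$ and use (4.3). ∎

### 4.3. The main term

It remains to prove (2.1). The Euler product in (2.1) converges absolutely, by Lemma 1.5 and Proposition 4.3.

Suppose first that $f$ is supported in one open orthant. We may assume that this orthant meets $V(\mathbf R)$. After absorbing signs into the $a_i$ and $b_j$, we may take it to be the positive orthant.

Choose $\rho\in C_c(\mathbf R)$ with $\rho\ge0$ and $\sum_{m\in\mathbf Z}\rho(u-m)=1$, so that $\int\rho=1$. Put
$$W_\infty(z)=f(\pi(z))\prod_{i,j<n}\rho(\log z_{ij}),\qquad W_p=g_p\circ\pi .$$
The function $W_\infty$ has compact support in $\mathbf R_{>0}^{n^2}$. For $m\in\mathbf Z^k$, let $D(m)$ be the positive matrix with $D_{ij}=\exp(m_{ij})$ for $i,j<n$, and with all row and column products equal to $B$. By Lemma 1.4,
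$$N(B;f,g)=\sum_{m\in\mathbf Z^k}\ \sum_{\substack{z\text{ reduced}\\ z\text{ over }U}}W_\infty\big(z/D(m)\big)\prod_pW_p(z). \tag{4.4}$$

The inner sum vanishes unless all entries of $D(m)$ are $\gg1$. The matrix $(\log D_{ij}(m)/\log B)$ has all row and column sums equal to 1. Counting lattice points in dilates of $\mathcal B$ shows that
$$\big(\operatorname{vol}(\mathcal B)+o(1)\big)(\log B)^k$$
values of $m$ satisfy $\min D_{ij}(m)\ge\exp\sqrt{\log B}$, and that only $o((\log B)^k)$ other values contribute to (4.4).

Each value of the second kind contributes $O(B^{n-r})$, by Lemma 4.1 applied with a constant multiple of $B$. By Proposition 4.3 and Lemma 1.5, each value of the first kind contributes
$$B^{n-r}\Big(\int f\,d\omega_\infty\prod_p\Big(1-\frac1p\Big)^k\int g_p\,d\omega_p+o(1)\Big),$$
uniformly in $m$. This proves (2.1) whenever the support of $f$ avoids the coordinate hyperplanes.

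Take $g=1$, for which the Euler product is positive, and compare with Proposition 4.2 for $\eta=1$. This shows that $\omega_\infty$ is finite on bounded sets.

For general $f$, multiply by a continuous cutoff that vanishes near the coordinate hyperplanes and equals 1 at distance at least $\eta$ from them. By Proposition 4.2, this changes the left side of (2.1) by $O_{f,g}(\eta^{1/3})$. Letting $\eta\to0$ proves (2.1), and with it Theorem 2.1. ∎
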